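\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Qb{\overline{\mathbb Q}}
\def\G{{\mathbf G}}
\def\bH{{\mathbf H}}
\def\cH{{\mathcal H}}
\def\g{{\mathfrak g}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\PGL{{\rm PGL}}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Motivic Galois representations with large image]{On motivic Galois
representations with large image and small ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 1$ and every prime $p\equiv 1 \bmod 4$, we construct a
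motivic representation $G_\Q\to \GL_m(\Z_p)$ with open image, unramified
outside $\{2,p,\infty\}$. Its image contains $\SL_m(\Z_p)$ for almost all
such~$p$. We also construct motivic $2$-adic representations of $G_\Q$,
unramified outside $\{2,\infty\}$, with open image in the groups of type
$B_n$, $C_n$, $G_2$, $F_4$ and $E_8$. Both results come from a substitute
for Hilbert's irreducibility theorem which holds at a fixed integral point.
\end{abstract}

\maketitle

Let $p$ be a prime number and let $G_\Q$ be the absolute Galois group of
$\Q$. Two methods are known to produce continuous representations
$\rho:G_\Q\to\GL_m(\Z_p)$ with open image for large $m$. One controls the
ramification, and the other yields motivic representations.

The first method is due to Greenberg \cite{Greenberg}, who worked with
regular primes and free pro-$p$ Galois groups. Maire \cite{Maire} reached
every $m$ and every odd $p$, with ramification in $\{p,\infty\}$ for
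$p\equiv 3\bmod 4$ and in $\{2,p,\infty\}$ for $p\equiv 1\bmod 4$. Recently
A.~Ray \cite{Ray} removed the prime~$2$ and treated many other reductive
groups; see also Lim--Maire \cite{LM}. These representations are built by
solving embedding problems, and nothing suggests that they come from geometry.

The second method specializes a family of varieties with large monodromy.
In this way Katz \cite{KatzNote} obtained motivic representations with open
image for even $m\geq 6$, when $p\equiv 1$ modulo $3$ or $4$. The same method
gives the motives of type $G_2$ of Dettweiler--Reiter \cite{DR}, and those of
type $E_7$ and $E_8$ of Yun \cite{Yun}, which answer a question of Serre. The
point of specialization is provided by Hilbert's irreducibility theorem, or
by conditions of bad reduction at auxiliary primes, so new ramified primes
appear. For $m=3$ there is also an example of van Geemen--Top \cite{vGT},
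which is not self-dual and has good reduction outside~$2$.

We show that one can have both properties at once. With the same ramification
as in \cite{Maire}, and in every dimension, we prove (\S\ref{ss_descent} and
\S\ref{ss_full}):

\begin{Theorem}\label{A}
Let $m\geq 1$. For every prime $p\equiv 1\bmod 4$ there is a motivic
representation $\rho:G_\Q\to\GL_m(\Z_p)$ such that:
\begin{itemize}
\item[$(i)$] $\rho$ is unramified outside $\{2,p,\infty\}$;
\item[$(ii)$] the image of $\rho$ is open;
\item[$(iii)$] for all but finitely many $p$, the image of $\rho$ contains
$\SL_m(\Z_p)$.
\end{itemize}
\end{Theorem}

Consequently, for $m$ odd and almost all $p\equiv 1\bmod 4$, the groups
$\SL_m(\Z_p)$ and $\SL_m(\F_p)$ are Galois groups over $\Q$ of extensions
unramified outside $\{2,p,\infty\}$ (Corollary~\ref{coro_SL}).

\begin{Example}
For $m\geq 3$ all these representations occur in the cohomology of one
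explicit variety over $\Z[1/2]$. Write a point of the circle $u^2+v^2=1$ as
$u+iv$. The variety is
$$x_1\cdots x_{m-1}z^4=i,\qquad
y^2=i^{m+1}(1+i)(1-x_1)\cdots(1-x_{m-1})(1-z^4)\neq 0,$$
where $x_1,\dots,x_{m-1},z$ run over the circle.
\end{Example}

For $p=2$ a single prime ramifies, and we obtain a positive answer to Serre's
question with the smallest possible set of ramified primes
(\S\ref{ss_two}):

\begin{Theorem}\label{B}
Let $\G$ be the split adjoint group of type $B_n$ or $C_n$ $(n\geq 2)$,
$G_2$, $F_4$ or~$E_8$. There is a motivic representation
$\rho:G_\Q\to\G(\Q_2)$ which has open image and is unramified outside
$\{2,\infty\}$.
\end{Theorem}

The families we use live on $U={\mathbb P}^1-\{0,1,\infty\}$. This curve has
only finitely many points over a given ring of $S$-integers, so Hilbert's
theorem says nothing about them. Our main technical result is that one of
these points is nevertheless generic. Let $\ell$ be a prime, let $\zeta$ be a
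root of unity of order $\ell$ (of order $4$ if $\ell=2$), and put
$K=\Q(\zeta)$. Then $\zeta$ is a point of $U$ over $\Z[\zeta,1/\ell]$. We
prove (\S\ref{ss_main}):

\begin{Theorem}\label{C}
Let $\G$ be a simple adjoint group over $\Qb_\ell$, and let
$\rho:\pi_1(U_K)\to\G(\Qb_\ell)$ be continuous. Suppose that
$\rho(\pi_1(U_{\Qb}))$ is a pro-$\ell$ group and is Zariski dense in $\G$.
Let $g_0$ be the local monodromy at $0$, and let $\bH$ be the monodromy group
of the specialization of $\rho$ at~$\zeta$. Then
$$\dim \G-\dim\bH\leq \dim Z_\G(g_0).$$
If $g_0$ is regular, then either $\bH=\G$, or $\G=\PGL_m$ and $\bH$ is the
stabilizer of a line or of a hyperplane.
\end{Theorem}

The idea is the following. Like the subgroups of $\SL_m(\Z_p)$ used in
\cite{Maire}, the geometric pro-$\ell$ fundamental group of $U$ has two
generators. They correspond to the functions $t$ and $1-t$, whose values at
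$\zeta$ are independent modulo $\ell$-th powers. From this we deduce that
$G_K$ permutes transitively the pro-$\ell$ paths from the cusp $0$ to
$\zeta$. Every element of the geometric monodromy group is then the product
of a Galois element at $\zeta$ and of a Galois element at the cusp. The
latter is constrained by $g_0$, so the Galois image at $\zeta$ must be large.

Frattini quotients have long been used to control specializations; see Serre
\cite[\S10.6]{SerreMW}, and \cite{BGJT} for pro-$\ell$ towers. Those criteria
concern the arithmetic monodromy group, whereas we only use the Frattini
quotient of the geometric fundamental group. Our computation of leading terms
modulo $\ell$ is close in spirit to an argument of Deligne \cite{Deligne}.
The use of a rational automorphism of order $4$ to obtain coefficients in
$\Q(i)$ goes back to \cite{vGT} and \cite{KatzNote}.

\begin{Remark}
For $p\equiv 3\bmod 4$ the variety above gives representations with Zariski
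dense image in $\GL_m(\Q_p(i))$, but not representations over $\Z_p$. We do
not remove the prime $2$ from Theorem~\ref{A}, and we do not treat the types
$D_n$, $E_6$ and $E_7$.
\end{Remark}

Section 1 collects what we need on $\pi_1(U)$, on hypergeometric sheaves and
on compatible systems. Section 2 contains the group theory. Theorem~\ref{C}
is proved in Section~3, and Theorems \ref{A} and \ref{B} in Section~4.

\medskip
{\bf Notations.}

$\bullet$ $\ell$ and $p$ are primes, possibly equal. We put $N=\ell$ if
$\ell$ is odd, and $N=4$ if $\ell=2$. We fix a root of unity $\zeta$ of
order $N$ and put $K=\Q(\zeta)$.

$\bullet$ The {\it monodromy group} of a representation is the Zariski
closure of its image. An element of a reductive group of rank $r$ is
{\it regular} if its centralizer has dimension $r$.

$\bullet$ A $p$-adic representation of $G_k$ is {\it motivic} if, after
extension of scalars, it is a subquotient of a Tate twist of the \'etale
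cohomology of a projective variety over $k$, not necessarily geometrically
connected. A $\G$-valued representation is motivic if its composite with some
faithful representation of $\G$ is.

\section{On the line minus three points: the results we need}

\subsection{Two sections of the fundamental group}

Let $F$ be the maximal pro-$\ell$ quotient of
$\pi_1(U_{\Qb},\overrightarrow{01})$. It is the free pro-$\ell$ group on the
standard loops $x$ around $0$ and $y$ around $1$. Let $\Pi$ be the
corresponding quotient of $\pi_1(U_K,\overrightarrow{01})$:
$$1\longrightarrow F\longrightarrow \Pi\longrightarrow G_K\longrightarrow 1 .$$
The tangential base point gives a section $s_0:G_K\to\Pi$. Write
${}^\sigma g=s_0(\sigma)gs_0(\sigma)^{-1}$. Let $\chi$ be the $\ell$-adic
cyclotomic character and let $F'$ be the closed commutator subgroup of $F$.
By \cite[\S2--3]{Ihara},
\begin{equation}\label{eq_ihara}
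{}^\sigma x=x^{\chi(\sigma)},\qquad
{}^\sigma y=f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma,\qquad
\text{with } f_\sigma\in F'.
\end{equation}

A path from $\overrightarrow{01}$ to $\zeta$ gives a second section
$s_\zeta$. The specialization at $\zeta$ of a representation $\rho$ of $\Pi$
is $\rho\circ s_\zeta$. Define a continuous map $\gamma:G_K\to F$ by
$$s_\zeta(\sigma)=\gamma(\sigma)\,s_0(\sigma).$$
The quotient $F/F'$ is the Galois group of the tower generated by the
functions $t^{1/\ell^n}$ and $(1-t)^{1/\ell^n}$. The element $s_0(\sigma)$
fixes these functions, because their Puiseux expansions at $0$ are rational.
The element $s_\zeta(\sigma)$ acts on them as $\sigma$ acts on their values
at $\zeta$. Hence, with suitable sign conventions,
\begin{equation}\label{eq_kummer}
\gamma(\sigma)\equiv x^{\kappa_\zeta(\sigma)}\,y^{\kappa_{1-\zeta}(\sigma)}
\pmod{F'},
\end{equation}
where $\kappa_c:G_K\to\Z_\ell(1)$ is the Kummer cocycle of a compatible
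system of $\ell^n$-th roots of~$c$.

\subsection{Hypergeometric sheaves}

Let $a,b\in(\Z/N)^m$ satisfy $a_j\neq b_k$ for all $j,k$. Let $\lambda$ be a
place of $K$ above $p$. Consider $X=({\mathbb G}_m-\{1\})^m$ over
$\Z[\zeta,1/\ell p]$, with the product map $\mu:X\to{\mathbb G}_m$. Let
${\mathcal L}$ be the rank one $K_\lambda$-sheaf on $X$ attached to the
$\mu_N$-torsor of $N$-th roots of
$$\prod_{j=1}^m x_j^{a_j}(1-x_j)^{b_j-a_j}.$$
Let $\cH_\lambda(a,b)$ be the restriction of $R^{m-1}\mu_!{\mathcal L}$ to $U$.

\begin{theo}[Katz, Levelt]\label{theo_hyp}
$(i)$ The sheaf $\cH_\lambda(a,b)$ is lisse of rank $m$ on $U$ over
$\Z[\zeta,1/\ell p]$, and pure of weight $m-1$. The sheaves
$R^n\mu_!{\mathcal L}$ with $n\neq m-1$ vanish on $U$.

$(ii)$ Its geometric monodromy is absolutely irreducible. In a suitable basis
the local monodromies at $0$ and $\infty$ are $A$ and $B^{-1}$, where $A$ and
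$B$ are the companion matrices of $\prod_j(T-\zeta^{a_j})$ and
$\prod_j(T-\zeta^{b_j})$.

$(iii)$ Geometrically, it is the only local system with these characteristic
polynomials at $0$ and $\infty$ whose monodromy at $1$ is a pseudo-reflection.
\end{theo}

\begin{proof}
See \cite[Theorem 8.4.2 and \S8.17]{ESDE} and \cite[Proposition 3.3 and
Theorem 3.5]{BH}.
\end{proof}

Since $\zeta$ and $1-\zeta$ are units outside $\ell$, the stalk
$\cH_\lambda(a,b)_\zeta$ is a representation of $G_K$ unramified outside
$\ell p$. By $(i)$ and the trace formula, its Frobenius characteristic
polynomials have coefficients in $K$ and do not depend on $\lambda$.

\subsection{Compatible systems}

Let $k$ and $E$ be number fields. Let $(V_\lambda)$ be an $E$-rational
compatible system, in the sense of Serre, of semisimple representations of
$G_k$, indexed by all finite places of $E$. Let $\G_\lambda$ be the monodromy
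group of $V_\lambda$.

\begin{theo}[Serre, Hui]\label{theo_indep}
The group of components of $\G_\lambda$, the rank of $\G_\lambda$, and the
rank of the derived group of $\G_\lambda^\circ$ do not depend on $\lambda$.
\end{theo}

\begin{proof}
See \cite[Theorem 3.19 and Remark 3.22]{Hui1} and \cite[\S2.5]{Hui2}.
\end{proof}

\begin{theo}[Hui]\label{theo_res}
Suppose that the $V_\lambda$ are subquotients of a fixed Tate twist of the
cohomology of a fixed smooth projective variety. Suppose also that they are
absolutely irreducible, and that all simple factors of the
$\G_\lambda^\circ$ are of type $A$. Then the reduction of $V_\lambda$ is
absolutely irreducible for almost all $\lambda$.
\end{theo}

\begin{proof}
This is \cite[Theorem 1.2]{Hui2}. That theorem has two local hypotheses. The
bound on tame inertia weights holds by the theorems of Fontaine--Laffaille
and Fontaine--Messing. Potential semistability, uniformly in $\lambda$, holds
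by \cite[Proposition 6.3.2]{Berthelot}.
\end{proof}

\section{Algebraic groups and monodromy}

\subsection{Subgroups of small codimension}

The next lemma is classical.

\begin{lemm}\label{lemm_codim}
Let $\G$ be a simple adjoint group of rank $r$ over an algebraically closed
field of characteristic $0$. Let $\bH$ be a proper closed subgroup of
codimension at most~$r$. Then $\G=\PGL_{r+1}$, and $\bH$ is the stabilizer of
a line or of a hyperplane.
\end{lemm}

\begin{proof}
Clearly $\bH^\circ\neq 1$. Suppose that $\bH^\circ$ is reductive, of rank
$s\geq 1$. The orthogonal complement ${\mathfrak h}^\perp$ for the Killing
form is a self-dual ${\mathfrak h}$-module. It is faithful, because its
kernel is an ideal of $\g$. So it has at least $2s$ nonzero weights. Its zero
weight space has dimension at least $r-s$. The codimension is then at least
$r+s>r$, a contradiction.

Hence $\bH^\circ$ lies in a maximal parabolic subgroup $P$, attached to a
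simple root $\alpha$. For each simple root $\beta$, the sum of the simple
roots along the path from $\alpha$ to $\beta$ in the Dynkin diagram is a root
of the unipotent radical of $P$. This gives $r$ roots, so there are no
others, and $\bH^\circ=P=\bH$. In particular the highest root is one of these
sums. This forces type $A_r$, with $\alpha$ at one end of the diagram.
\end{proof}

\begin{lemm}\label{lemm_open}
Let $\G$ be $\GL_m$ or an absolutely simple group over $\Q_p$. A compact
Zariski dense subgroup of $\G(\Q_p)$ is open.
\end{lemm}

\begin{proof}
Its Lie algebra is stable under the adjoint action of $\G$, hence is an ideal
of $\g$. Its image in each nontrivial quotient of $\G$ is infinite, so this
ideal is $\g$.
\end{proof}

\subsection{Hypergeometric groups}

Let $A,B$ be as in Theorem \ref{theo_hyp}.

\begin{prop}\label{prop_geom}
Let $m\geq 3$.

$(i)$ If $\lambda\mid \ell$, the closure of $\langle A,B\rangle$ in
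$\GL_m(K_\lambda)$ is a pro-$\ell$ group.

$(ii)$ If $a=(0,\dots,0,1)$, the Zariski closure of $\langle A,B\rangle$
contains $\SL_m$.

$(iii)$ If $N=4$, $a=(0,\dots,0)$ and $b=(2,\dots,2)$, this Zariski closure
is ${\rm Sp}_m$ for $m$ even and ${\rm O}_m$ for $m$ odd.
\end{prop}

\begin{proof}
$(i)$ Modulo $\lambda$, both $A$ and $B$ reduce to the companion matrix of
$(T-1)^m$, whose order is a power of $\ell$.

$(ii)$ Let $\g$ be the Lie algebra of the Zariski closure, acting on
$V=\Qb^{\,m}$, and let $A=A_sA_u$ be the Jordan decomposition. By Clifford's
theorem, $V$ is a direct sum of irreducible $\g$-modules of equal dimension.
Now $\log A_u\in\g$ has a Jordan block of size $m-1>m/2$. So $V$ is an
irreducible $\g$-module.

Write $V=W\oplus D$, where $A_s$ is $1$ on $W$ and $\zeta$ on the line $D$.
The numbers $1,\zeta,\zeta^{-1}$ are distinct, and $A_s$ normalizes $\g$.
Hence $\g=\g_0\oplus\g_+\oplus\g_-$, with $\g_0$ block diagonal,
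$\g_+\subset{\rm Hom}(D,W)$ and $\g_-\subset{\rm Hom}(W,D)$. The subspace
$D\oplus\g_+D$ is stable under $\g$, so $\g_+={\rm Hom}(D,W)$. The same
argument in $V^\vee$ gives $\g_-={\rm Hom}(W,D)$. These two spaces generate
$\mathfrak{sl}_m$.

$(iii)$ See \cite[Theorem 6.5]{BH}. The group is primitive and infinite
modulo scalars, because $A$ is a regular unipotent element.
\end{proof}

\subsection{Rigid triples in exceptional groups}\label{ss_triples}

Let $\G$ be split of type $G_2$, $F_4$ or $E_8$. It is both adjoint and
simply connected. Let $C_1$ be the regular unipotent class. Let $C_0$ be the
class of involutions, and $C_\infty$ the unipotent class, given by the table:
$$\begin{array}{l|ccc}
\G & G_2 & F_4 & E_8\\ \hline
\text{centralizer for } C_0 & A_1\widetilde A_1 & A_1C_3 & D_8\\
C_\infty & \widetilde A_1 & A_1+\widetilde A_1 & 4A_1\\
\text{dimensions of the centralizers for } C_0,C_1,C_\infty
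& 6,2,6 & 24,4,24 & 120,8,120
\end{array}$$

\begin{theo}[Guralnick--Malle \cite{GM}, Guralnick--L\"ubeck--Yu \cite{GLY}]
\label{theo_triple}
Over an algebraically closed field of characteristic $0$, the triples
$(g_0,g_1,g_\infty)\in C_0\times C_1\times C_\infty$ with product $1$ form a
single orbit under conjugation. Each of them generates a Zariski dense
subgroup of~$\G$.
\end{theo}

For $G_2$ see also \cite{DR}. For $E_8$ the triple was predicted in
\cite{Yun}. The three dimensions in the table add up to $\dim\G$, which means
that the corresponding local system on $U({\mathbb C})$ is cohomologically
rigid.

\begin{prop}\label{prop_triple}
There is a continuous representation $\rho:\pi_1(U_\Q)\to\G(\Q_2)$ with local
monodromies in $C_0$, $C_1$, $C_\infty$, whose geometric image is a Zariski
dense pro-$2$ group.
\end{prop}

\begin{proof}
The variety of triples is a $\G$-torsor over $\Q$. It has a point over
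$\Q_2$, since $H^1(\Q_2,\G)=1$ by Kneser's theorem. Let
$\Gamma\subset\G(\Q_2)$ be the group generated by this triple.

Klevdal and Patrikis \cite{KP} have shown that an irreducible,
cohomologically rigid $\G$-local system with quasi-unipotent local monodromy
is integral. Hence some conjugate of $\Gamma$ lies in $\G({\mathcal O})$,
where ${\mathcal O}$ is the ring of integers of a finite extension of $\Q_2$.
We show that the reduction of this conjugate is a $2$-group.

Grade the roots by the weighted Dynkin diagram of $C_\infty$. In the three
cases the highest root has degree $3$. Let $P$ be the parabolic subgroup
given by the roots of degree $\geq 0$, and let $R$ be its normal subgroup
generated by the root groups of degree $\geq 2$. These root groups commute
with each other, because no root has degree $\geq 4$. So $R$ has exponent $2$
in characteristic $2$. The element $g_\infty$ lies in a conjugate of $R$.
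Since $\G/P$ is proper, we can choose the conjugating element in
$\G({\mathcal O})$, after enlarging ${\mathcal O}$. Therefore the reduction
of $g_\infty$ has square $1$.

The reduction of $\Gamma$ is thus generated by two elements of square $1$,
whose product is unipotent. It is a $2$-group. So the closure of $\Gamma$ is
pro-$2$, and the triple defines a continuous representation $\rho$ of
$\pi_1(U_{\Qb},\overrightarrow{01})$.

Let $\sigma\in G_\Q$. The local monodromies of $g\mapsto\rho({}^\sigma g)$ are
conjugate to the $g_j^{\chi(\sigma)}$, which still lie in $C_j$. By Theorem
\ref{theo_triple} there is a unique $D_\sigma\in\G(\Qb_2)$ such that
$\rho({}^\sigma g)=D_\sigma\rho(g)D_\sigma^{-1}$ for all~$g$. Uniqueness
shows that $\sigma\mapsto D_\sigma$ is a homomorphism to $\G(\Q_2)$. It is
continuous, because the orbit map from $\G$ to the variety of triples is an
isomorphism. This extends $\rho$ to
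$\pi_1(U_\Q)=\pi_1(U_{\Qb})\rtimes G_\Q$.
\end{proof}

\section{Specialization at a root of unity}

\subsection{Transitivity on paths}

The following proposition says that $G_K$ acts transitively on the
pro-$\ell$ paths from $\overrightarrow{01}$ to $\zeta$. The prime $\ell$ need
not be regular.

\begin{prop}\label{prop_trans}
The map $\gamma:G_K\to F$ is surjective. Moreover, if
$\gamma(\sigma)\in F'$ then $\chi(\sigma)=1$.
\end{prop}

\begin{proof}
Put $\Lambda=\F_\ell[[F]]=\F_\ell\langle\langle X_1,X_2\rangle\rangle$, where
$x=1+X_1$ and $y=1+X_2$. Let $I$ be the augmentation ideal.

$\bullet$ Let $\sigma\in G_K$. Then $\chi(\sigma)\equiv 1\bmod N$, and
$(1+X_j)^N=1+X_j^N$ with $N\geq 3$. Also $f_\sigma\in F'\subset 1+I^2$. So
(\ref{eq_ihara}) gives ${}^\sigma X_j\equiv X_j \bmod I^3$ for $j=1,2$. It
follows that
\begin{equation}\label{eq_two}
{}^\sigma c\equiv c \pmod{I^{n+2}}\qquad\text{for all } n\geq 0
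\text{ and } c\in I^n .
\end{equation}

$\bullet$ The element $1-\zeta$ is a uniformizer at $\ell$, and the unit
$\zeta$ is not an $\ell$-th power in $K$. So they are independent in
$K^\times/K^{\times \ell}$. By Kummer theory and (\ref{eq_kummer}), there are
$\sigma_1,\sigma_2\in G_K$ such that
$$\gamma(\sigma_j)\equiv 1+X_j\pmod{I^2}.$$

$\bullet$ Let $G_K$ act on the set $F$ by
$\sigma\star g=s_\zeta(\sigma)\,g\,s_0(\sigma)^{-1}
=\gamma(\sigma)\,{}^\sigma g$, and extend this action linearly to $\Lambda$.
For $c\in I^n$, congruence (\ref{eq_two}) gives
$$(\sigma_j-1)\star c\equiv X_j\,c\pmod{I^{n+2}}.$$
By induction on $n$,
$$(\sigma_{j_1}-1)\cdots(\sigma_{j_n}-1)\star 1\equiv
X_{j_1}\cdots X_{j_n}\pmod{I^{n+1}}.$$
The left side is a linear combination of elements
$\sigma\star 1=\gamma(\sigma)$, and the monomials on the right span
$I^n/I^{n+1}$. Hence the set $\gamma(G_K)$ spans $\Lambda/I^n$ for every $n$.

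$\bullet$ Let $Q$ be a finite quotient of $F$. The augmentation ideal of
$\F_\ell[Q]$ is nilpotent, so the image of $\gamma(G_K)$ in $Q$ spans
$\F_\ell[Q]$. But $Q$ is a basis of $\F_\ell[Q]$, so this image is all of
$Q$. As $\gamma(G_K)$ is compact, it equals $F$.

Finally, if $\gamma(\sigma)\in F'$ then $\kappa_\zeta(\sigma)=0$. So $\sigma$
fixes an $\ell^n$-th root of $\zeta$ for each $n$. That root has order
$N\ell^n$, whence $\chi(\sigma)=1$.
\end{proof}

\subsection{Main Theorem}\label{ss_main}

\begin{proof}[Proof of Theorem \ref{C}]
Since the geometric image of $\rho$ is pro-$\ell$, $\rho$ factors through
$\Pi$. We may take $g_0=\rho(x)$.

Let $g\in F'$. By Proposition \ref{prop_trans} there is $\sigma\in G_K$ with
$\gamma(\sigma)=g$ and $\chi(\sigma)=1$. By (\ref{eq_ihara}), $s_0(\sigma)$
commutes with $x$. Therefore
$$\rho(g)=\rho(s_\zeta(\sigma))\,\rho(s_0(\sigma))^{-1}\in
\bH\cdot Z_\G(g_0).$$
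The group $\rho(F)$ is Zariski dense in $\G$, so $\rho(F')$ is Zariski dense
in $[\G,\G]=\G$. The product map $\bH\times Z_\G(g_0)\to\G$ is thus dominant,
which proves the inequality. The last assertion follows from Lemma
\ref{lemm_codim}.
\end{proof}

\begin{rema}
The choice of the point matters. Take $\ell=2$ and the Legendre family of
elliptic curves. The fibres at the three points $-1$, $2$, $1/2$ of
$U(\Z[1/2])$ have complex multiplication. The fibre at $i$ has $j$-invariant
$128$, and has none.
\end{rema}

\section{Applications}

\subsection{Galois representations over $K=\Q(\zeta)$}

\begin{theo}\label{theo_K}
Let $m\geq 3$ and $a=(0,\dots,0,1)$. Let $b\in(\Z/N)^m$ have no entry equal
to $0$ or $1$. For every finite place $\lambda$ of $K$, the monodromy group
of $V_\lambda=\cH_\lambda(a,b)_\zeta$ is $\GL_m$.
\end{theo}

\begin{proof}
$\bullet$ Take first $\lambda\mid\ell$. A companion matrix is regular, and so
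is its image in $\PGL_m$. By Proposition \ref{prop_geom}, Theorem \ref{C}
applies to the projectivization of $\cH=\cH_\lambda(a,b)$. The projective
monodromy group $\bH$ of $V_\lambda$ is therefore $\PGL_m$, or the stabilizer
of a line, or the stabilizer of a hyperplane.

Let $c$ be an automorphism of $\Qb_\ell/\Q_\ell$ with $c(\zeta)=\zeta^{-1}$,
and let $\cH^c$ be obtained by applying $c$ to the coefficients. By Theorem
\ref{theo_hyp} $(iii)$, $\cH^c$ and $\cH^\vee$ are geometrically isomorphic.
By Schur's lemma they differ by a character of $G_K$. So $V_\lambda$ has a
stable line if and only if it has a stable hyperplane. For $m\geq 3$ the
stabilizer of a line stabilizes no hyperplane, and conversely. Hence
$\bH=\PGL_m$.

The determinant of $V_\lambda$ has weight $m(m-1)\neq 0$, so it has infinite
image. Thus the monodromy group of $V_\lambda$ is $\GL_m$.

$\bullet$ Now let $\lambda$ be arbitrary. By Theorem \ref{theo_indep}, the
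monodromy group of the semisimplification of $V_\lambda$ is connected and
reductive, of rank $m$ and of semisimple rank $m-1$. The only such subgroup
of $\GL_m$ is $\GL_m$. In particular $V_\lambda$ is irreducible, hence equal
to its semisimplification.
\end{proof}

\subsection{Galois representations over $\Q$ via $K=\Q(i)$}\label{ss_descent}

From now on $\ell=2$ and $\zeta=i$. Let $m\geq 3$.

Let $S$ be the torus $u^2+v^2=1$ over $\Z[1/2]$. Over $\Z[i,1/2]$ the
coordinate $u+iv$ identifies $S$ with ${\mathbb G}_m$, and conjugation
inverts this coordinate. The point of coordinate $i$ is $(u,v)=(0,1)$. It is
a {\it rational} point of $S$, of order $4$.

Let $x_1,\dots,x_{m-1},z$ be the coordinates on $S^m$, and put $x_m=z^4$. The
equation $x_1\cdots x_m=i$ defines a subscheme of $S^m$ over $\Z[1/2]$. On
this subscheme consider the function
$$\phi=i^{m+1}(1+i)\prod_{j=1}^m(1-x_j).$$
Conjugation multiplies $\prod_j(1-x_j)$ by $(-1)^m/i$, and multiplies
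$i^{m+1}(1+i)$ by $(-1)^m i$. So $\phi$ is defined over $\Z[1/2]$.

Let $Y$ be given by $y^2=\phi\neq 0$; this is the variety of the
Introduction. It is smooth over $\Z[1/2]$, of relative dimension $m-1$. The
maps $z\mapsto iz$ and $y\mapsto -y$ define an action of
$\Delta=\Z/4\times\Z/2$ on $Y$ over $\Z[1/2]$.

For a character $\theta:\Z/4\to K^\times$, let $V_\lambda(\theta)$ be the
eigenspace of $H^{m-1}_c(Y_{\Qb},K_\lambda)$ for the character
$\theta\otimes{\rm sign}$ of $\Delta$. It is a representation of $G_\Q$.

Over $\Z[i,1/2]$, the scheme $Y$ is a $\Delta$-torsor over the fibre
$\mu^{-1}(i)\subset X$. Let $\psi$ be the quadratic character of $G_K$ given
by a square root of $i^{m+1}(1+i)$; it is unramified outside $2$. Comparing
with the definition of ${\mathcal L}$, we get
\begin{equation}\label{eq_descent}
V_\lambda(\theta)|_{G_K}\simeq\cH_\lambda(a,b)_i\otimes\psi,\qquad
a=(0,\dots,0,e),\quad b=(2,\dots,2,e+2).
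\end{equation}
Here $e=0$ for $\theta$ trivial, and $e=1$ for one of the two faithful
characters, which we call $\theta_1$.

\begin{prop}\label{prop_Y}
Let $\theta$ be trivial or equal to $\theta_1$. The $V_\lambda(\theta)$ form
a $K$-rational compatible system of dimension $m$. For $\lambda\mid p$, the
representation $V_\lambda(\theta)$ is unramified outside $\{2,p,\infty\}$. It
embeds in $H^{m-1}(\overline Y_{\Qb},K_\lambda)$, where $\overline Y$ is a
smooth projective compactification of~$Y_\Q$.
\end{prop}

\begin{proof}
Let $f:Y\to{\rm Spec}\,\Z[1/2p]$. The $\theta\otimes{\rm sign}$-part of
$Rf_!K_\lambda$ is concentrated in degree $m-1$, lisse of rank $m$, and pure
of weight $m-1$. Indeed, this can be checked over the \'etale cover
$\Z[i,1/2p]$, where it is Theorem \ref{theo_hyp} $(i)$. Compatibility then
follows from the trace formula. Finally, the kernel of
$H^{m-1}_c(Y_{\Qb})\to H^{m-1}(\overline Y_{\Qb})$ has weights $<m-1$, so it
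meets $V_\lambda(\theta)$ trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}, $(i)$ and $(ii)$]
Let $m\geq 3$. By (\ref{eq_descent}) and Theorem \ref{theo_K}, the monodromy
group of $V_\lambda(\theta_1)$ is $\GL_m$ for every $\lambda$. If $\lambda$
lies above $p\equiv 1\bmod 4$, then $K_\lambda=\Q_p$. A stable lattice gives
$\rho:G_\Q\to\GL_m(\Z_p)$. It is motivic and satisfies $(i)$ by Proposition
\ref{prop_Y}. It satisfies $(ii)$ by Lemma \ref{lemm_open}.

For $m=1$ take the cyclotomic character. For $m=2$ take the Tate module of
the curve $y^2=(x+1)(x^2+1)$, which has discriminant $-2^8$ and $j$-invariant
$128$. It has no complex multiplication, so $(ii)$ and $(iii)$ are Serre's
theorems \cite{SerreAb}, \cite{Serre72}.
\end{proof}

\subsection{The image for almost all $p$}\label{ss_full}

\begin{proof}[Proof of Theorem \ref{A}, $(iii)$]
Let $m\geq 3$ and $V_\lambda=V_\lambda(\theta_1)$. Let
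$\overline G\subset\GL_m(\F_p)$ be the residual image of $\rho$.

By Jordan's theorem there is an integer $J$, depending only on $m$, such that
every subgroup of $\GL_m(\F_p)$ of order prime to $p$ has an abelian subgroup
of index at most $J$. The absolutely irreducible representations of such a
group have dimension at most $J$.

Let ${\rm Ad}^0V_\lambda$ be the space of endomorphisms of trace zero. By
Proposition \ref{prop_Y}, the K\"unneth formula and Poincar\'e duality,
Theorem \ref{theo_res} applies to the systems ${\rm Sym}^JV_\lambda$ and
${\rm Ad}^0V_\lambda$. So for $p$ large both have absolutely irreducible
reduction.

As $\dim{\rm Sym}^JV_\lambda>J$, the group $\overline G$ has an element of
order $p$. Let ${\mathbf S}\subset\SL_m$ be the algebraic group over $\F_p$
generated by the one-parameter groups $\exp(t\log g)$, for $g\in\overline G$
of order~$p$. Its Lie algebra is a nonzero $\overline G$-stable subspace of
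$\mathfrak{sl}_m$. Hence ${\mathbf S}=\SL_m$.

By Nori's theorem \cite[Theorem B]{Nori}, for $p$ large the elements of order
$p$ of $\overline G$ and those of ${\mathbf S}(\F_p)$ generate the same
group. So $\overline G\supset\SL_m(\F_p)$. The closed commutator subgroup of
$\rho(G_\Q)$ is then a subgroup of $\SL_m(\Z_p)$ which maps onto
$\SL_m(\F_p)$. For $p\geq 5$ it is $\SL_m(\Z_p)$, by \cite[Chapter IV,
\S3.4, Lemma 3 and Exercise 1]{SerreAb}.
\end{proof}

\begin{coro}\label{coro_SL}
Let $m\geq 3$ be odd. For almost all primes $p\equiv 1\bmod 4$, there is a
motivic surjection $G_\Q\to\SL_m(\Z_p)$ unramified outside $\{2,p,\infty\}$.
If moreover $m$ is prime to $p-1$, there is also one onto $\GL_m(\Z_p)$.
\end{coro}

\begin{proof}
Let $\chi_p$ be the $p$-adic cyclotomic character. The character $\det\rho$
is Hodge--Tate and pure of weight $m(m-1)$. So
$\det\rho=\varepsilon\chi_p^{-m(m-1)/2}$, with $\varepsilon$ of finite order.
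The values of $\varepsilon$ lie in $\Q(i)$, hence $\varepsilon^4=1$. As $m$
is odd, $\det\rho=\eta^m$ for $\eta=\varepsilon^m\chi_p^{-(m-1)/2}$.

The representation $\rho\otimes\eta^{-1}$ has determinant $1$. Its image has
the same commutator subgroup as that of $\rho$, so this image is
$\SL_m(\Z_p)$. If $m$ is prime to $p(p-1)$, a further twist by $\chi_p$ has
surjective determinant.
\end{proof}

\subsection{Galois representations ramified only at $2$}\label{ss_two}

\begin{proof}[Proof of Theorem \ref{B} for the types $B_n$ and $C_n$]
Take $m=2n+1$ or $m=2n$, and $\theta$ trivial. The sheaf ${\mathcal L}$ is
then quadratic. So $\cH=\cH_\lambda(a,b)$ and $V=V_\lambda(\theta)$, for
$\lambda\mid 2$, are defined over $\Q_2$.

By Proposition \ref{prop_geom} $(iii)$, the projective geometric monodromy
group of $\cH$ is an adjoint group $\G\subset\PGL_m$ of type $B_n$ or $C_n$.
It is split over $\Q_2$, because it has a rational regular unipotent element,
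namely the monodromy at $0$. It is its own normalizer in $\PGL_m$, so it
contains the image of $\pi_1(U_K)$.

By Theorem \ref{C} and (\ref{eq_descent}), the projective image of $G_K$ on
$V$ is Zariski dense in $\G$. The projective image of $G_\Q$ normalizes it,
so it lies in $\G(\Q_2)$, where it is open by Lemma \ref{lemm_open}. By
Proposition \ref{prop_Y}, this representation is unramified outside
$\{2,\infty\}$, and $V\otimes V^\vee$ is motivic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} for the types $G_2$, $F_4$ and $E_8$]
Let $\rho$ be as in Proposition \ref{prop_triple}, and call $w$ the
coordinate on $U$. We show that the specialization
$\rho_{-1}:G_\Q\to\G(\Q_2)$ at $w=-1$ has the required properties.

$\bullet$ {\it The image.} Pull $\rho$ back along
$$w=\Big(\frac{t+1}{t-1}\Big)^2 .$$
This double cover sends $t=0$ and $t=\infty$ to $w=1$, without ramification.
It sends $t=1$ to $w=\infty$ and $t=-1$ to $w=0$, with ramification index $2$.
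The class $C_0$ consists of involutions, so the pullback extends across
$t=-1$. We get a new representation of $\pi_1(U_K)$. Its geometric image is
pro-$2$ and Zariski dense, and its monodromy at $t=0$ is regular unipotent.

The point $t=i$ maps to $w=-1$. By Theorem \ref{C}, $\rho_{-1}(G_K)$ is
Zariski dense in $\G$. By Lemma \ref{lemm_open}, the image of $\rho_{-1}$ is
open.

$\bullet$ {\it The ramification.} The point $-1$ lies in $U(\Z[1/2])$. So the
inertia groups at odd primes act trivially on the maximal pro-$2$ quotient of
$\pi_1(U_{\Qb},-1)$ \cite[Expos\'e XIII]{SGA1}. Their images under
$\rho_{-1}$ centralize a Zariski dense subgroup of the adjoint group $\G$.
They are therefore trivial.

$\bullet$ {\it The motive.} F\ae rgeman \cite{Fae} has proved that an
irreducible rigid $\G$-local system on a complex curve, with quasi-unipotent
local monodromy, is of geometric origin. So there are a dense open
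$U'\subset U$ and a smooth projective morphism $f:Z\to U'$ such that
${\mathcal V}={\rm Ad}\circ\rho$ occurs geometrically in some
${\mathcal W}=R^jf_*\Qb_2$. By spreading out and specializing, we may assume
that $f$ is defined over a number field $L$.

The sheaf ${\mathcal V}$ is geometrically irreducible, and ${\mathcal W}$ is
geometrically semisimple. Hence
${\mathcal V}\otimes M\subset{\mathcal W}$ over $L$, where $M\neq 0$ is the
space of geometric homomorphisms ${\mathcal V}\to{\mathcal W}$. It follows
that ${\mathcal V}\otimes{\mathcal V}^\vee$ is a subquotient of
${\mathcal W}\otimes{\mathcal W}^\vee$. It is therefore a subquotient of a
Tate twist ${\mathcal W}'$ of a cohomology sheaf of $Z\times_{U'}Z$.

Take invariants under the geometric inertia group at $w=-1$. This operation
is exact on subquotients of ${\mathcal W}'$, by geometric semisimplicity. By
the local invariant cycle theorem, the invariants of ${\mathcal W}'$ are a
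quotient of the twisted cohomology of the fibre at $-1$ of a regular
projective model of $Z\times_{U'}Z$. So the stalk of
${\mathcal V}\otimes{\mathcal V}^\vee$ at $-1$ is motivic over $L$.

A representation of $G_\Q$ embeds in the induction of its restriction to
$G_L$. So this stalk is motivic over $\Q$. Since $\g\otimes\g^\vee$ is a
faithful representation of $\G$, we conclude that $\rho_{-1}$ is motivic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGJT} R.~Benedetto, D.~Ghioca, J.~Juul, T.~Tucker,
{\it Specializations of Galois groups of PCF rational functions},
Math. Ann. (2025).

\bibitem{Berthelot} P.~Berthelot, {\it Alt\'erations de vari\'et\'es
alg\'ebriques (d'apr\`es A.~J. de Jong)}, S\'eminaire Bourbaki, Exp.~815,
Ast\'erisque 241 (1997).

\bibitem{BH} F.~Beukers, G.~Heckman, {\it Monodromy for the hypergeometric
function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem{Deligne} P.~Deligne, {\it Le groupe fondamental unipotent motivique
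de ${\mathbb G}_m-\mu_N$, pour $N=2,3,4,6$ ou $8$}, Publ. Math. IH\'ES 112
(2010).

\bibitem{DR} M.~Dettweiler, S.~Reiter, {\it Rigid local systems and motives
of type $G_2$}, with an appendix by M.~Dettweiler and N.~Katz, Compos. Math.
146 (2010).

\bibitem{Fae} J.~F\ae rgeman, {\it Motivic realization of rigid $G$-local
systems on curves and tamely ramified geometric Langlands}, arXiv preprint
(2024).

\bibitem{vGT} B.~van Geemen, J.~Top, {\it A non-selfdual automorphic
representation of $\GL_3$ and a Galois representation}, Invent. Math. 117
(1994).

\bibitem{Greenberg} R.~Greenberg, {\it Galois representations with open
image}, Ann. Math. Qu\'e. 40 (2016).

\bibitem{SGA1} A.~Grothendieck, {\it Rev\^etements \'etales et groupe
fondamental (SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{GLY} R.~Guralnick, F.~L\"ubeck, J.~Yu, {\it Rational rigidity for
$F_4(p)$}, Adv. Math. 302 (2016); arXiv:1511.06871.

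\bibitem{GM} R.~Guralnick, G.~Malle, {\it Rational rigidity for $E_8(p)$},
Compos. Math. 150 (2014); arXiv:1207.1464.

\bibitem{Hui1} C.~Y.~Hui, {\it Monodromy of Galois representations and
equal-rank subalgebra equivalence}, Math. Res. Lett. 20 (2013).

\bibitem{Hui2} C.~Y.~Hui, {\it Monodromy of subrepresentations and
irreducibility of low degree automorphic Galois representations},
J. Lond. Math. Soc. 108 (2023); arXiv:2208.04002.

\bibitem{Ihara} Y.~Ihara, {\it Braids, Galois groups, and some arithmetic
functions}, Proceedings of the ICM (Kyoto, 1990).

\bibitem{ESDE} N.~Katz, {\it Exponential sums and differential equations},
Ann. of Math. Studies 124, Princeton, 1990.

\bibitem{KatzNote} N.~Katz, {\it A note on Galois representations with big
image}, Enseign. Math. 65 (2019).

\bibitem{KP} C.~Klevdal, S.~Patrikis, {\it $G$-cohomologically rigid local
systems are integral}, Trans. Amer. Math. Soc. 375 (2022).

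\bibitem{LM} D.~Lim, C.~Maire, {\it Construction of non-odd Galois
representations with large image}, arXiv:2608.04577.

\bibitem{Maire} C.~Maire, {\it On Galois representations with large image},
Trans. Amer. Math. Soc. 376 (2023).

\bibitem{Nori} M.~Nori, {\it On subgroups of $\GL_n(\F_p)$}, Invent. Math. 88
(1987).

\bibitem{Ray} A.~Ray, {\it Galois representations ramified at one prime via
relative deformation theory}, arXiv:2609.03954.

\bibitem{SerreAb} J.-P.~Serre, {\it Abelian $\ell$-adic representations and
elliptic curves}, Benjamin, 1968.

\bibitem{Serre72} J.-P.~Serre, {\it Propri\'et\'es galoisiennes des points
d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem{SerreMW} J.-P.~Serre, {\it Lectures on the Mordell--Weil theorem},
Vieweg, 1989.

\bibitem{Yun} Z.~Yun, {\it Motives with exceptional Galois groups and the
inverse Galois problem}, Invent. Math. 196 (2014).

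\end{thebibliography}

\end{document}
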